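\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\alph*)}}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\CL}{\mathbb L}
\newcommand{\CM}{\mathcal M}
\newcommand{\oCM}{\overline{\mathcal M}}
\newcommand{\CC}{\mathcal C}
\newcommand{\CO}{\mathcal O}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CY}{\mathcal Y}
\newcommand{\Qo}{\mathcal Q^{\mathrm{ord}}}
\newcommand{\Qf}{\mathcal Q^{\mathrm{fr}}}
\newcommand{\sA}{\mathsf A}
\newcommand{\pt}{\mathsf p}
\newcommand{\blangle}{\big\langle}
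\newcommand{\brangle}{\big\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\title[Moduli of disks and the tautological ring]{Moduli of disks and the
tautological ring of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H10; 32G15 (Primary); 14C17; 30J10; 53D45 (Secondary)}

\begin{document}

\begin{abstract}
The boundary conditions used by Pandharipande, Solomon and Tessler to define
open descendent integrals determine a compact quotient of the moduli space of
stable disks. We compute the rational cohomology ring of this quotient and show
that every class is tautological. For $2g-1$ boundary points, the ring surjects
onto the tautological Chow ring of the moduli space of genus $g$ curves with
rational tails.

In the top degree, the surjection is an isomorphism and turns open descendent
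integrals into $\lambda_g\lambda_{g-1}$ integrals. This answers a question
raised by those authors. In low degrees it is again an isomorphism, and gives an
analog of the Mumford conjecture for disks. The proofs use a canonical spinor
carried by every disk with an odd number of boundary points, and a comparison of
even and odd theta characteristics.
\end{abstract}

\maketitle
\pagestyle{plain}
\tableofcontents

\section{Introduction}

\subsection{Open descendents}
Let $\oCM_{0,k,l}$ be the moduli space of stable disks with $k$ boundary and $l$
interior marked points. Throughout the paper,
\[
k=2n+1,\qquad n+l\geq 1 .
\]
The space is a compact manifold with corners of real dimension $2(n+l-1)$.
Pandharipande, Solomon and Tessler \cite{PST} defined open descendent integrals
\begin{equation}\label{eq:open}
\blangle\tau_{a_1}\cdots\tau_{a_l}\sigma^k\brangle^o_0
=2^{-n}\int_{\oCM_{0,k,l}} e\Big(\bigoplus_{i=1}^l\CL_i^{\oplus a_i};\mathbf s\Big),
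\qquad \sum_i a_i=n+l-1 .
\end{equation}
Here $\CL_i$ is the cotangent line at the $i^{th}$ interior point, and the Euler
class is taken relative to a multisection $\mathbf s$ on the boundary. The open
KdV and Virasoro conjectures of \cite{PST} were proved in all genera by Buryak
and Tessler \cite{BT}.

Closed descendent integrals are the top degree products in a cohomology ring.
The integrand of \eqref{eq:open} is a single relative class. Our aim is to
construct and compute the ring to which it belongs.

\subsection{The \texorpdfstring{$\lambda_g\lambda_{g-1}$}{lambda} integrals}
For $g\geq2$, let $\CM^{rt}_{g,l}$ be the moduli space of stable pointed curves
with a smooth component of genus $g$. Its tautological ring
\[
R^*(\CM^{rt}_{g,l})\subset A^*(\CM^{rt}_{g,l})
\]
is generated by the classes $\kappa_a$ pulled back from $\CM_g$, the cotangent
classes $\psi_i$, and the boundary divisors $D_I$. The divisor $D_I$, for
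$|I|\geq2$, parameterizes curves with a rational tail carrying exactly the
markings in $I$. Chow and cohomology groups have rational coefficients, and
cohomology is \v{C}ech cohomology.

The class $\lambda_g\lambda_{g-1}$ vanishes on the complement of
$\CM^{rt}_{g,l}$ in $\oCM_{g,l}$, so it defines a linear functional on
$R^{g-2+l}(\CM^{rt}_{g,l})$. Faber \cite{Fab} conjectured a formula for this
functional, of which several proofs are now available \cite{GP,LX,BS,GKLS,GZ}.

The evaluation of \eqref{eq:open} in \cite[Theorem 1.4]{PST} contains the same
double factorials as Faber's formula, with the number of boundary points in the
role of the genus. The authors point this out, and leave open whether the two
theories are directly connected \cite[Sections 1.5 and 1.7]{PST}. We show that
the coincidence is the top degree part of a ring homomorphism.

\subsection{Reduced disks}\label{sec:introred}
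A boundary node of a stable disk is \emph{legal} for an adjacent component if an
odd number of boundary marked points lie on the far side of the node. Since $k$
is odd, each boundary node is legal for exactly one of its two components. The
\emph{reduction} of a stable disk is obtained in three steps.
\begin{enumerate}
\item[(i)] Cut at all boundary nodes. Keep each node as a boundary point of the
component for which it is legal, and forget it on the other component.
\item[(ii)] Discard the disk components which are left with one boundary point
and no interior markings or nodes.
\item[(iii)] Forget the labels of the boundary points.
\end{enumerate}
The boundary conditions in \eqref{eq:open} can be chosen to depend only on the
reduction. Let
\[
r:\oCM_{0,k,l}\longrightarrow \CQ_{k,l}
\]
be the quotient which identifies stable disks with isomorphic reductions. The
interior of $\oCM_{0,k,l}$ is merely divided by the symmetric group $S_k$.

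\begin{thm}\label{thm:int}
The space $\CQ_{k,l}$ is compact and metrizable. The image of
$\partial\oCM_{0,k,l}$ has real codimension at least two, so $\CQ_{k,l}$ carries
the fundamental class $\frac1{k!}r_*[\oCM_{0,k,l}]$. The cotangent lines define
classes $\psi_i\in H^2(\CQ_{k,l})$, and
\[
\blangle\tau_{a_1}\cdots\tau_{a_l}\sigma^k\brangle^o_0
=\frac{k!}{2^n}\int_{\CQ_{k,l}}\psi_1^{a_1}\cdots\psi_l^{a_l}.
\]
\end{thm}

\subsection{The cohomology ring}
The geometry of $\CQ_{k,l}$ is governed by the following fact, proved in
Section~\ref{sec:spinor}. A disk with $2m+1$ boundary points admits a proper
holomorphic map $f$ to the upper half-plane, with poles exactly at these points,
such that
\[
df=\varphi^2
\]
for a holomorphic spinor $\varphi$. The map is unique up to real affine
transformations. We call $\varphi$ the \emph{canonical spinor}. It has $m$ zeros
in the disk.

The canonical spinors of the components of a reduced disk have $n$ zeros in
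total. Label them by a set $N$ of cardinality $n$, and write
\[
L=\{1,\ldots,l\},\qquad V=N\sqcup L .
\]
Let $\Qo_{k,l}\to\CQ_{k,l}$ be the branched cover on which the zeros are
labelled. Each $i\in V$ has a position $z_i$ in one of the disks. For a marking
on a sphere component, $z_i$ is the point where its tree of spheres is attached.
On $\Qo_{k,l}$ we will define the cotangent class $K_i$ of the disk at $z_i$,
the class $\Delta_{ij}$ of the locus $z_i=z_j$, and the classes $D_I$ of sphere
bubbling. We use the convention
\[
\Delta_{ii}=-K_i .
\]

Let $\sA_{n,l}$ be the commutative $\Q$-algebra with generators
$\Delta_{ij}=\Delta_{ji}$ for $i,j\in V$ and $D_I$ for $I\subset L$, $|I|\geq2$,
and relations
\begin{align}
&\Delta_{ij}(\Delta_{ih}-\Delta_{jh})=0, && i,j,h\in V, \tag{R1}\label{R1}\\
&D_I(\Delta_{ih}-\Delta_{jh})=0, && i,j\in I,\ h\in V, \tag{R2}\label{R2}\\
&D_ID_J=0, && I,J\text{ neither nested nor disjoint}, \tag{R3}\label{R3}\\
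&\Delta_{ij}=\textstyle\sum_{I\ni i,j}D_I, && i,j\in L,\ i\neq j, \tag{R4}\label{R4}\\
&K_i=2\textstyle\sum_{j\in N}\Delta_{ij}, && i\in V. \tag{R5}\label{R5}
\end{align}
The first four relations hold for points on any family of Riemann surfaces. The
last one comes from the canonical spinor. The group $S_N$ acts on $\sA_{n,l}$
and fixes the classes $D_I$ and
\begin{equation}\label{eq:psikappa}
\psi_i=K_i+\sum_{I\ni i}D_I\quad(i\in L),\qquad\qquad
\kappa_a=2\sum_{j\in N}K_j^a .
\end{equation}

\begin{thm}\label{thm:ring}
We have
\[
H^*(\Qo_{k,l})=\sA_{n,l},\qquad H^*(\CQ_{k,l})=(\sA_{n,l})^{S_N}.
\]
The ring $H^*(\CQ_{k,l})$ is generated by the classes $\kappa_a$, $\psi_i$ and
$D_I$. Writing $P(X)=\sum_d q^d\dim H^{2d}(X)$, we have
\begin{multline*}
1+\sum_{n+l\geq1}P(\CQ_{2n+1,l})\,y^n\frac{x^l}{l!}=\\
=\prod_{m\geq1}\frac1{1-q^{m-1}y^m}\cdot
\exp\left(\frac1{1-qy}\Big(x+q\sum_{s\geq2}P(\oCM_{0,s+1})\frac{x^s}{s!}\Big)\right).
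\end{multline*}
\end{thm}

In particular, $\dim H^{2d}(\CQ_{2n+1,0})$ is the number of partitions of $d$
with at most $n-d$ parts.

\subsection{From disks to closed curves}
Our main result relates $2g-1$ boundary points to genus $g$ in every
cohomological degree.

\begin{thm}\label{thm:main}
Let $g\geq2$ and $l\geq0$. There is a surjective ring homomorphism
\[
\rho:H^{2*}(\CQ_{2g-1,l})\longrightarrow R^*(\CM^{rt}_{g,l})
\]
which sends $\kappa_a$, $\psi_i$ and $D_I$ to the classes of the same name. For
every class $\alpha$ of top degree,
\begin{equation}\label{eq:main}
\int_{\oCM_{g,l}}\rho(\alpha)\,\lambda_g\lambda_{g-1}
=\frac{|B_{2g}|}{2^{3g-1}g}\int_{\CQ_{2g-1,l}}\alpha ,
\end{equation}
where $B_{2g}$ is the Bernoulli number.
\end{thm}

Theorems \ref{thm:int} and \ref{thm:main} immediately give the following.

\begin{cor}\label{cor:num}
The quotient of $H^*(\CQ_{2g-1,l})$ by the kernel of its intersection pairing is
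isomorphic to the quotient of $R^*(\CM^{rt}_{g,l})$ by the kernel of the
$\lambda_g\lambda_{g-1}$ pairing. Moreover,
\[
\int_{\oCM_{g,l}}\psi_1^{a_1}\cdots\psi_l^{a_l}\,\lambda_g\lambda_{g-1}
=\frac{|B_{2g}|}{2^{2g-1}(2g)!}\,
\blangle\tau_{a_1}\cdots\tau_{a_l}\sigma^{2g-1}\brangle^o_0 .
\]
\end{cor}

The proof does not use the general formula for either side. It uses Faber's
evaluation for $l=1$ to fix a constant, and the positivity of the open integral
for $l=1$ to fix a sign. So the disk formula of \cite{PST} and Faber's formula
are geometric consequences of one another.

In low degrees, disks recover the entire stable cohomology of the moduli space
of curves.

\begin{cor}\label{cor:mumford}
Fix $j$ and $l$. For all sufficiently large $g$, the map $\rho$ induces an
isomorphism
\[
H^j(\CQ_{2g-1,l})\overset{\sim}{\longrightarrow}H^j(\CM^{rt}_{g,l}).
\]
The monomials of degree $d$ in $\kappa_1,\kappa_2,\ldots$ form a basis of
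$H^{2d}(\CQ_{2n+1,0})$ if and only if $2d\leq n$.
\end{cor}

\subsection{Context and motivation}

\subsubsection{The common relation}
A disk with $2g-1$ boundary points carries a spinor with $g-1$ zeros. A theta
characteristic on a curve of genus $g$ also has degree $g-1$. It has no
preferred section, but we will see that the tautological classes behave as if it
did. The relevant Euler class equals its own negative, because there are both
even and odd theta characteristics. Thus a form of \eqref{R5} holds in both
theories. By Theorem~\ref{thm:ring}, the disks satisfy no further relations, and
so $\rho$ exists.

\subsubsection{Boundary conditions}
The canonical spinor accounts for several features of \cite{PST}. When boundary
points collide, it retains a pole exactly if their number is odd. This is the
distinction between legal and illegal nodes. The differential $df$ gives a
section of $\CL_{l+1}$ which depends only on the reduction. On a general fiber
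of $\oCM_{0,k,l+1}\to\oCM_{0,k,l}$, this section has $n$ double zeros and $l$
simple zeros. The total is the factor $k-1+l$ in the open dilaton equation,
which is described as unexpected in \cite[Section 1.8]{PST}.

\subsubsection{Earlier work}
The reduction is a variant of the base operation of \cite[Section 3.3]{PST}. A
different treatment of the boundary, by gluing in further moduli spaces, is the
point insertion technique of Tessler and Zhao \cite{TZ}, which extends
unpublished work of Solomon and Tessler. The role of spin structures in the open
theory is explained by Dijkgraaf and Witten \cite{DW}.

The skew-symmetric matrix in Proposition~\ref{prop:spinor} is familiar from the
spinor representation of minimal spheres with planar ends \cite{KS}. On the
closed side, the use of Chern classes on fiber powers of the universal curve
follows Faber \cite{Fab}. The quadratic form in Section~\ref{sec:closed} is
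Mumford's \cite{Mum}, and the sign rule for its isotropic subbundles is due to
Edidin and Graham \cite{EG}. Faber's formula was derived from a related system
of relations, the half-spin relations, in \cite{GKLS,GZ}.

\subsubsection{Scope}
The identity of numbers in Corollary~\ref{cor:num} also follows by comparing the
two known formulas. Theorems \ref{thm:ring} and \ref{thm:main} imply Looijenga's
vanishing of $R^d(\CM_g)$ for $d>g-2$ \cite{Lo1}, and the bound of
Pandharipande, Pixton and Zvonkine \cite{PPZ} on $\dim R^d(\CM_g)$. These
consequences are not new. What is new is the cohomology ring of the disk theory
and its map to the closed theory. For example, the bound of \cite{PPZ} turns out
to be exactly the Betti number of $\CQ_{2g-1,0}$.

We prove nothing about open surfaces of positive genus, and we do not determine
the kernel of $\rho$. For $l=0$, the kernel contains the Faber--Zagier relations
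\cite{PP}. Whether they generate it is the problem of the completeness of those
relations.

\subsection{Plan of the paper}
The canonical spinor is constructed in Section~\ref{sec:spinor}. We use it in
Section~\ref{sec:reduced} to describe the topology and the strata of
$\CQ_{k,l}$. Theorems \ref{thm:int}, \ref{thm:ring} and \ref{thm:main} are
proved in Sections \ref{sec:int}, \ref{sec:ring} and \ref{sec:closed}
respectively.

\section{The canonical spinor}\label{sec:spinor}

\subsection{Spin Blaschke products}
Let $\D$ be the open unit disk and $\T$ the unit circle. A \emph{Blaschke
product} is a proper holomorphic map $\beta:\D\to\D$. If $\beta$ has degree $d$,
it extends to a rational function which is an unramified covering of $\T$ and
has $d-1$ critical points in $\D$.

We say $\beta$ is \emph{spin} if all zeros of $\beta'$ in $\D$ have even order.
Then $d=2m+1$, and the divisor of $\beta'$ in $\D$ is $2Z$ for an effective
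divisor $Z$ of degree $m$.

\begin{prop}\label{prop:spinor}
Let $X\subset\T$ have $2m+1$ elements. There is a spin Blaschke product $\beta$
with $\beta^{-1}(1)=X$. It is unique up to postcomposition with an automorphism
of $\D$ fixing $1$.
\end{prop}

\begin{proof}
Identify the source and the target with the upper half-plane, so that $X$
becomes a set of real numbers $x_j$ and the point $1$ of the target becomes
$\infty$. The Blaschke products with $\beta^{-1}(1)=X$ become the functions
\[
f(z)=c-\sum_j\frac{t_j}{z-x_j},\qquad c\in\R,\quad t_j>0 .
\]
The derivative $f'$ has double poles and no real zeros. Its zeros are symmetric
under conjugation. So $\beta$ is spin if and only if $f'=\varphi^2$ for a
rational function $\varphi$. In that case,
\[
\varphi(z)=\sum_j\frac{v_j}{z-x_j},\qquad v_j^2=t_j .
\]

Let $M$ be the matrix with entries $M_{jh}=(x_j-x_h)^{-1}$ for $j\neq h$ and
with zero diagonal. For any real vector $v$, the function $\varphi$ above
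satisfies
\begin{equation}\label{eq:square}
\varphi(z)^2=\sum_j\frac{v_j^2}{(z-x_j)^2}+\sum_j\frac{2v_j(Mv)_j}{z-x_j}.
\end{equation}
We must therefore show that $\ker M$ is a line spanned by a vector with no zero
entry.

Since $M$ is skew-symmetric of odd size, it has a nonzero real null vector $v$.
By \eqref{eq:square}, the corresponding $\varphi$ has no real zeros. If $v_j=0$,
then $\varphi(x_j)=(Mv)_j=0$, a contradiction. So no nonzero null vector has a
zero entry. It follows that $\ker M$ has dimension one.
\end{proof}

The automorphisms of $\D$ fixing $1$ act simply transitively on $\D$. So there
is exactly one product $\beta_X$ as in the proposition with $\beta_X(0)=0$. We
write $2Z_X$ for the divisor of $\beta_X'$ in $\D$. The assignment $X\mapsto
Z_X$ commutes with $\Aut\D$. We call the points of $Z_X$ the \emph{zeros} of the
marked disk.

\subsection{Degenerations}

\begin{lm}\label{lm:limit}
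Let $X_t=\{x_{t,1},\ldots,x_{t,2m+1}\}$ be a sequence of subsets of $\T$ with
$2m+1$ elements, such that each $x_{t,j}$ converges. Let $X$ be the set of
points which are the limit for an odd number of indices $j$. Then
$\beta_{X_t}\to\beta_X$ locally uniformly in $\D$.
\end{lm}

\begin{proof}
Write
\[
F_t=\frac{1+\beta_{X_t}}{1-\beta_{X_t}}
=\sum_j\mu_{t,j}\frac{x_{t,j}+z}{x_{t,j}-z},
\qquad \mu_{t,j}>0,\quad\sum_j\mu_{t,j}=1 .
\]
It suffices to treat subsequences along which the weights converge. Let $X'$ be
the set of all limit points. Away from $X'$, the functions $F_t$ converge
locally uniformly on $\C$ to
\[
F=\sum_{x\in X'}\mu_x\frac{x+z}{x-z},\qquad\mu_x\geq0,\quad\sum_x\mu_x=1 .
\]
The function $\beta=(F-1)/(F+1)$ is a Blaschke product with $\beta(0)=0$ and
$\beta^{-1}(1)=\{x\mid\mu_x>0\}$. By Hurwitz's theorem, it is spin. By
Proposition~\ref{prop:spinor}, it remains to show that $\mu_x>0$ exactly for
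$x\in X$.

On $\T$ we have
\[
zF'(z)=-\sum_{x\in X'}\frac{2\mu_x}{|x-z|^2}.
\]
So $\ord_xF'=-2$ if $\mu_x>0$, and $\ord_xF'=0$ otherwise. Choose a small disk
$U$ around $x$ which is symmetric with respect to $\T$. For large $t$, the total
order of $F_t'$ in $U$ equals $\ord_xF'$ by the argument principle. The zeros of
$F_t'$ in $U$ lie off $\T$, have even order, and are paired by reflection. They
contribute a multiple of $4$. If $s$ of the points converge to $x$, the poles
contribute $-2s$. Hence
\[
\ord_xF'\equiv-2s\pmod 4,
\]
and $\mu_x>0$ if and only if $s$ is odd.
\end{proof}

Let $\mathcal B_n$ be the space of spin Blaschke products of degree at most
$2n+1$ which fix $0$, with the topology of locally uniform convergence. By
Lemma~\ref{lm:limit}, it is a compact metrizable space.

\subsection{The zeros as coordinates}
We recall a theorem of Heins \cite{Hei}; see also \cite{Zak}. Every effective
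divisor of degree $d-1$ in $\D$ is the critical divisor of a Blaschke product of
degree $d$, and this product is unique up to postcomposition with $\Aut\D$.

If $Z_X=w_1+\cdots+w_m$, write
\[
\beta_X'(z)=u_X(z)\prod_{j=1}^m(z-w_j)^2,\qquad
\vartheta(X)=\frac{u_X(0)}{|u_X(0)|}\in\T .
\]

\begin{prop}\label{prop:coord}
The map $X\mapsto(Z_X,\vartheta(X))$ is a homeomorphism from the space of
subsets of $\T$ with $2m+1$ elements onto $\Sym^m\D\times\T$. For $\zeta\in\T$,
we have $\vartheta(\zeta X)=\zeta^{-(2m+1)}\vartheta(X)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:spinor}, the sets $X$ correspond bijectively to the
spin Blaschke products of degree $2m+1$ fixing $0$. By Heins' theorem, those
with a given critical divisor form one orbit under multiplication by $\T$.
Multiplying the product by $\zeta$ multiplies $\vartheta$ by $\zeta$. So the map
is bijective. It is continuous by Lemma~\ref{lm:limit}. Both spaces are
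manifolds of dimension $2m+1$, so it is a homeomorphism by invariance of domain.
The last assertion follows from $\beta_{\zeta X}(z)=\beta_X(\zeta^{-1}z)$.
\end{proof}

\section{Moduli of reduced disks}\label{sec:reduced}

\subsection{Orderings and framings}
We fix $k$ and $l$ and omit them from the notation. For $I\subset L$, let
$\D[I]$ be the Fulton--MacPherson space \cite{FM} of points in $\D$ labelled by
$I$. It is a complex manifold, proper over $\D^I$. It parameterizes
configurations in which colliding points are replaced by trees of stable
spheres.

A \emph{reduced disk} is a finite disjoint union of disks $\Sigma_v$, each with
a set of $2m_v+1$ unlabelled boundary points and a Fulton--MacPherson
configuration labelled by a set $L_v$, such that
\[
\sum_vm_v=n,\qquad\coprod_vL_v=L,\qquad m_v+|L_v|\geq1 .
\]
The reduction of a stable disk is of this form. Indeed, if there are $c$ disk
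components, step (i) of Section~\ref{sec:introred} leaves an odd number of
boundary points on each, and $k+c-1$ in total.

Conversely, every reduced disk is a reduction. To see this, start with one
$\Sigma_v$ and attach each of the others to it, by gluing one of its boundary
points to an unmarked boundary point of $\Sigma_v$. So $\CQ$ is the set of
isomorphism classes of reduced disks.

An \emph{ordering} is a labelling by $N$ of the zeros of the $\Sigma_v$, counted
with multiplicity. A \emph{framing} is an ordering together with a tangent
direction to the disk at $z_i$ for each $i\in V$. Denote the sets of isomorphism
classes by $\Qo$ and $\Qf$. The torus $T=\T^V$ rotates the directions, and
\[
\Qo=\Qf/T,\qquad\CQ=\Qo/S_N .
\]
The stabilizers in $T$ come from rotations of the $\Sigma_v$ which preserve the
boundary points. So they are finite, of exponent dividing $k!$.

\subsection{Topology}
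Given a framed reduced disk and $i\in V$, let $\xi_i$ be the isomorphism from
the disk containing $z_i$ to $\D$ which sends $z_i$ to $0$ and the chosen
direction to the positive one. We record the following data, where $+$ denotes
one point compactification.
\begin{enumerate}
\item For $i\in V$, the product $\beta_i\in\mathcal B_n$ of the set of boundary
points in the coordinate $\xi_i$.
\item For $i,j\in V$, the element $\xi_i\circ\xi_j^{-1}\in(\Aut\D)^+$.
\item For $i\in I\subset L$, the configuration of the points of $I$ in the
coordinate $\xi_i$, as an element of $\D[I]^+$.
\end{enumerate}
In (b) and (c), we record $\infty$ if the points do not lie on one disk. These
data determine the framed reduced disk. They embed $\Qf$ in a compact metrizable
space, and we give it the subspace topology. For the moment, $\Qo$ and $\CQ$ are
topologized as quotients of $\Qf$.

\begin{lm}\label{lm:top}
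The spaces $\Qf$, $\Qo$ and $\CQ$ are compact and metrizable. The map
$r:\oCM_{0,k,l}\to\CQ$ is a quotient map.
\end{lm}

\begin{proof}
Consider a sequence in $\Qf$ whose data converge. Write $i\sim j$ if the limit
of $\xi_i\circ\xi_j^{-1}$ is finite. This means that the hyperbolic distance
from $z_i$ to $z_j$ stays bounded, so $\sim$ is an equivalence relation.

Let $A$ be an equivalence class and $i\in A$. In the coordinate $\xi_i$, the
framed configuration of the points of $A$ converges, and the other points leave
every compact subset of $\D$. By Hurwitz's theorem, the zeros associated to the
limit of $\beta_i$ are exactly the limits of the points of $A\cap N$. So the
limiting data come from a framed reduced disk with one component for each
equivalence class. Thus $\Qf$ is compact, and its quotients by compact groups
are compact and metrizable.

Since $r$ is surjective, it remains to prove that it is continuous. Smooth disks
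are dense and $\CQ$ is metrizable. So it is enough to consider a sequence of
smooth disks $\Sigma_t$ converging to a stable disk $\Sigma$.

For each disk component $v$ of $\Sigma$, there are uniformizations of $\Sigma_t$
in which each boundary marked point converges to the special point of $v$
through which it is reached. In these uniformizations, the interior markings
carried by $v$ and its trees of spheres converge in the Fulton--MacPherson
space. For different $v$, the hyperbolic distance between the centers of the
uniformizations tends to infinity.

The boundary points of $v$ which receive an odd number of marked points are its
own marked points and its legal nodes. Let $2m_v+1$ be their number. By
Lemma~\ref{lm:limit}, the spin Blaschke products of $\Sigma_t$ converge to the
one determined by these points. Hence $m_v$ of the zeros of $\Sigma_t$ converge
to the zeros of $v$. Since $\sum_vm_v=n$, this accounts for all the zeros. We
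can therefore choose framings of $\Sigma_t$ whose data converge to those of a
framing of $r(\Sigma)$.
\end{proof}

\subsection{Strata}
An ordered reduced disk determines a partition $P$ of $V$, whose blocks are the
sets of labels on the individual disks. Let $S_P\subset\Qo$ be the corresponding
stratum. The closure of $S_P$ meets only strata of partitions which refine $P$.

For a block $A$ and a base point $b\in A$, put
\[
Y_A=\D^{A\cap N}\times\D[A\cap L],\qquad
Y_A^0=\{z_b=0\}\subset Y_A,\qquad k_A=2|A\cap N|+1 .
\]
Uniformize the disk of $A$ so that $z_b=0$ and $\vartheta=1$. By
Proposition~\ref{prop:coord}, this can be done in $k_A$ ways, and the
configuration in $Y_A^0$ then determines the boundary points. We obtain a
homeomorphism
\begin{equation}\label{eq:strata}
S_P\simeq\prod_{A\in P}Y^0_A/\boldsymbol\mu_{k_A},
\end{equation}
where the roots of unity act by rotation. In particular, $S_P$ has real
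dimension $2(n+l-|P|)$.

\subsection{Line bundles}
By a line bundle on $\Qo$ we mean a $T$-equivariant line bundle on $\Qf$. Its
$k!$-th power descends to an ordinary line bundle on $\Qo$. Dividing by $k!$
defines its first Chern class. An equivariant section localizes this class to
the zero set of the section. The first example is the cotangent line $K_i$ of
the disk at $z_i$. We use the same symbol for its Chern class.

Near a point of $\Qf$ with partition $P$, the coordinates $\xi_b$ at the base
points give a continuous map to $\prod_{A\in P}Y_A$. On $Y_A$ we have the
divisors $\Delta_{ij}$, with equation $z_i-z_j$, and the boundary divisors
$D_I$. We pull back their local equations. If the labels of a divisor do not lie
in one block, we take the local equation $1$.

Two such charts differ by continuously varying automorphisms of $\D$, and by
forgetting points which stay away from the collision in question. Both
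operations preserve the divisors. So the local equations agree up to continuous
nowhere vanishing factors. These factors are unique, since configurations of
distinct points are dense by \eqref{eq:strata}. We obtain line bundles
$\CO(\Delta_{ij})$ and $\CO(D_I)$ on $\Qo$ with sections. Their Chern classes
are denoted by $\Delta_{ij}$ and $D_I$.

For $i\in L$, the standard isomorphism on the Fulton--MacPherson space
identifies the cotangent line at the marked point with
\[
\CL_i=K_i\otimes\CO\Big(\sum_{I\ni i}D_I\Big).
\]
This bundle is $S_N$-equivariant. Its $k!$-th power descends to $\CQ$ and pulls
back under $r$ to the same power of the cotangent line on $\oCM_{0,k,l}$. We set
$\psi_i=c_1(\CL_i)$, in agreement with \eqref{eq:psikappa}.

\section{Proof of Theorem \ref{thm:int}}\label{sec:int}

\subsection{The fundamental class}
Put $d=n+l-1$. By \cite[Section 2.5]{PST}, the space $\oCM_{0,k,l}$ has an
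orientation which is invariant under relabelling. It is compatible with the
complex orientation of the fibers of the map forgetting an interior point.

Let $\CQ'\subset\CQ$ be the closed locus of disconnected reduced disks. If a
stable disk has a boundary node, its tree of disk components has at least two
leaves. By stability, the reduction does not discard a leaf. Therefore
\[
r^{-1}(\CQ')=\partial\oCM_{0,k,l}.
\]
By \eqref{eq:strata}, the strata of $\CQ'$ have dimension at most $2d-2$. So
$H^{2d}(\CQ,\CQ')\to H^{2d}(\CQ)$ is an isomorphism. The integral in
Theorem~\ref{thm:int} is defined by
\[
\int_\CQ\alpha=\frac1{k!}\int_{\oCM_{0,k,l}}r^*\tilde\alpha,
\]
where $\tilde\alpha$ is the unique relative lift of $\alpha$.

\subsection{Norms of multisections}
By \cite[Sections 3.5 and 3.7]{PST}, the boundary condition in \eqref{eq:open}
may be taken to be a nowhere vanishing direct sum
\[
\mathbf s=\bigoplus_{i=1}^l\bigoplus_{j=1}^{a_i}s_{ij}
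\]
of \emph{special canonical} multisections $s_{ij}$ of $\CL_i$. This means that
$s_{ij}$ depends only on the component carrying the marking $i$, with its
illegal nodes forgotten, and is invariant under permutations of the remaining
boundary special points. In particular, the value of $s_{ij}$ depends only on
the reduction and is preserved by isomorphisms of reductions.

Extend each $s_{ij}$ over $\oCM_{0,k,l}$ so that the direct sum is transverse to
zero. By compactness, there is a multiple $M$ of $k!$ which clears the
denominators of all the weights. If $s_{ij}$ has local branches $s_\gamma$ with
weights $w_\gamma$, put
\[
\nu_{ij}=\prod_\gamma s_\gamma^{Mw_\gamma}.
\]
This is a globally defined, single valued section of $\CL_i^{M}$.

The section $\nu=\bigoplus\nu_{ij}$ vanishes exactly where a branch of the
extended multisection vanishes. The local degree of a direct sum of sections of
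line bundles is additive under products in each summand. So the local degree of
$\nu$ at a zero is $M^d$ times the signed weight of that zero. Hence
\begin{equation}\label{eq:norm}
M^d\,2^n\blangle\tau_{a_1}\cdots\tau_{a_l}\sigma^k\brangle^o_0
=\int_{\oCM_{0,k,l}}e\Big(\bigoplus_i(\CL_i^M)^{\oplus a_i};\nu\Big).
\end{equation}

The boundary values of $\nu$ descend to a nowhere vanishing section over $\CQ'$.
It is continuous because $\partial\oCM_{0,k,l}\to\CQ'$ is a quotient map. Its
relative Euler class in $H^{2d}(\CQ,\CQ')$ lifts $M^d\prod\psi_i^{a_i}$. So the
right side of \eqref{eq:norm} equals $k!\,M^d\int_\CQ\prod\psi_i^{a_i}$.
Together with Lemma~\ref{lm:top}, this proves the theorem. \qed

\section{Proof of Theorem \ref{thm:ring}}\label{sec:ring}

\subsection{The relations}

\begin{lm}\label{lm:rel}
Relations \eqref{R1}--\eqref{R5} hold in $H^*(\Qo)$.
\end{lm}

\begin{proof}
The Chern class of a line bundle annihilates any class which restricts to zero
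on the zero set of a section. On the locus $z_i=z_j$, the bundles
$\CO(\Delta_{ih})$ and $\CO(\Delta_{jh})$ agree for $h\neq i,j$, and
$\CO(\Delta_{ij})$ is the common tangent line. This gives \eqref{R1} and
\eqref{R2}. The divisors in \eqref{R3} are disjoint. Relation \eqref{R4} holds
for the local equations.

To prove \eqref{R5}, fix a point of $\Qf$, and let $A$ be the block containing
$i$. Near this point,
\[
\beta_i'(z)=u(z)\prod_{j\in A\cap N}\big(z-\xi_i(z_j)\big)^2,
\]
where $u(0)$ is a continuous nowhere vanishing function of the framed disk. The
function $\beta_i\circ\xi_i$ on the disk does not depend on the framing.

For $i\in L$, the number $\beta_i'(0)$ therefore defines a section of $K_i$ with
divisor $2\sum_{j\in N}\Delta_{ij}$. For $i\in N$, the number $\beta_i'''(0)$
defines a section of $K_i^3$ with divisor
$2\sum_{j\in N\setminus\{i\}}\Delta_{ij}$. Since $\Delta_{ii}=-K_i$, both cases
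give \eqref{R5}.
\end{proof}

We obtain a homomorphism $\sA_{n,l}\to H^*(\Qo)$. We show that it is surjective,
and then compare dimensions.

\subsection{Thom classes}
In this section, the base point $b$ of a block $A$ is chosen in $A\cap L$
whenever this set is nonempty. Put
\[
\theta_A=D_{A\cap L}\prod_{j\in (A\cap N)\setminus\{b\}}\Delta_{bj},\qquad
\theta_P=\prod_{A\in P}\theta_A,
\]
where the factor $D_{A\cap L}$ is omitted if $|A\cap L|\leq1$. By \eqref{R1} and
\eqref{R2}, these elements of $\sA_{n,l}$ do not depend on the base points.

Let $F_A\subset Y_A^0$ be the locus where all positions are $0$. It is a point
if $|A\cap L|\leq1$, and is $\oCM_{0,|A\cap L|+1}$ otherwise. If $\D$ is
replaced by $\C$ in the definition of $Y_A^0$, scaling makes the resulting space
a vector bundle over $F_A$. The space $Y_A^0$ is the open unit ball bundle for
the norm $\max_j|z_j|$. The divisors in $\theta_A$ cut out the zero section
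transversally. So, by the Thom isomorphism,
\begin{equation}\label{eq:thom}
H_c^*(Y_A^0)=\theta_A\cdot H^*(F_A).
\end{equation}
The group $\boldsymbol\mu_{k_A}$ acts trivially on \eqref{eq:thom}, since its
action extends to the circle.

By Keel's theorem \cite{Keel}, the ring $H^*(F_A)$ has generators $D_I$ for
$I\subset A\cap L$, $|I|\geq2$. The relations are \eqref{R3} and
\begin{equation}\label{eq:keel}
\sum_{\{i,j\}\subset I\subset A\cap L}D_I=0,\qquad i,j\in A\cap L,\quad i\neq j .
\end{equation}
In this form of the presentation, $D_{A\cap L}$ is the class of the tangent line
at the extra marking.

List the partitions of $V$ as $P_1,P_2,\ldots$, with each partition preceding
all coarser ones. The sets $X_t=\bigcup_{s\leq t}S_{P_s}$ are closed. The
divisors in $\theta_{P_t}$ have no common point in $X_{t-1}$, so $\theta_{P_t}$
lifts to $H^*(\Qo,X_{t-1})$. By \eqref{eq:strata} and \eqref{eq:thom}, the
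multiples of this lift by polynomials in the $D_I$ span
\[
H^*(X_t,X_{t-1})=H^*_c(S_{P_t}).
\]
These groups lie in even degrees, so all connecting homomorphisms vanish. We
conclude that $\sA_{n,l}\to H^*(\Qo)$ is surjective, and that
\begin{equation}\label{eq:basis}
H^*(\Qo)\simeq\bigoplus_P\ \theta_P\cdot\bigotimes_{A\in P}H^*(F_A)
\end{equation}
as graded vector spaces.

\subsection{Completeness of the relations}
Let $J_t\subset\sA_{n,l}$ be the ideal generated by the $\theta_{P_s}$ with
$s\geq t$. Since $P_1$ consists of singletons, $\theta_{P_1}=1$ and $J_1$ is the
whole ring. Fix $t$ and write $P=P_t$. We show that the cyclic module
$J_t/J_{t+1}$ is a quotient of $\bigotimes_{A\in P}H^*(F_A)$.

By \eqref{R1} and \eqref{R2}, if $i$ and $j$ are in the same block, then
\begin{equation}\label{eq:move}
\theta_P\Delta_{ih}=\theta_P\Delta_{jh}\qquad\text{for all }h\in V .
\end{equation}

First, suppose $I$ is not contained in a block. By \eqref{R3}, either
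$\theta_PD_I=0$ or $I$ is the union of the sets $A\cap L$ which it meets. In the
second case, let $P'$ be obtained by merging the blocks which meet $I$. By
\eqref{R2}, the product $\theta_PD_I$ is a multiple of $\theta_{P'}$. In both
cases, $\theta_PD_I\in J_{t+1}$.

Next, suppose $i$ and $j$ are in different blocks. By \eqref{eq:move}, we may
replace them by the base points in the product $\theta_P\Delta_{ij}$. If both
base points are in $L$, the product lies in $J_{t+1}$ by \eqref{R4} and the
preceding paragraph. Otherwise one of the two blocks is contained in $N$. Then,
by \eqref{R1}, the product equals $\theta_{P'}$, where $P'$ merges the two
blocks. Again $\theta_P\Delta_{ij}\in J_{t+1}$.

Finally, let $b$ be the base point of a block $A$. Multiply relation \eqref{R5}
for $i=b$ by $\theta_P$. Using the last paragraph and \eqref{eq:move}, we find
\[
\theta_PK_b\equiv2\sum_{j\in A\cap N}\theta_P\Delta_{bj}
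=-2|A\cap N|\,\theta_PK_b\pmod{J_{t+1}} .
\]
So $k_A\theta_PK_b\in J_{t+1}$. With \eqref{eq:move}, this shows that
$\theta_P\Delta_{ij}\in J_{t+1}$ also for $i,j\in A$.

Thus the only generators which can act nontrivially on $J_t/J_{t+1}$ are the
$D_I$ with $I$ contained in a block. They satisfy \eqref{R3}, and \eqref{R4}
becomes \eqref{eq:keel}. This proves the claim. Comparing with \eqref{eq:basis}
gives $\dim\sA_{n,l}\leq\dim H^*(\Qo)$. Hence $\sA_{n,l}=H^*(\Qo)$. Since
$\CQ=\Qo/S_N$, the ring $H^*(\CQ)$ is the ring of invariants.

\subsection{Invariants}
The invariants are spanned by symmetrizations of monomials. A symmetrization is
a sum over distinct values in $N$ of a set of dummy indices. By inclusion and
exclusion, it is a linear combination of sums of monomials in which the dummy
indices range over $N$ independently.

Let $j$ be a dummy index in such a sum. Suppose the monomial has a factor
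$\Delta_{hj}$, where $h$ is another dummy index or an element of $L$. By
\eqref{R1}, we may replace $j$ by $h$ in all the other factors. By \eqref{R5},
the sum over $j$ then gives a factor $K_h/2$. If there is no such factor, $j$
occurs only in a power $K_j^a$, and the sum over $j$ gives $\kappa_a/2$.

Removing the dummy indices one at a time, we arrive at a polynomial in the
$\kappa_a$, the $D_I$, and the $\Delta_{ih}$ with $i,h\in L$. By \eqref{R4} and
\eqref{eq:psikappa}, it is a polynomial in $\kappa_a$, $\psi_i$ and $D_I$.

Choose monomial bases of the rings $H^*(F_A)$ which depend only on $A\cap L$.
Then \eqref{eq:basis} gives a basis of $H^*(\Qo)$ which is permuted by $S_N$,
and the Betti numbers of $\CQ$ count its orbits. A block with $m$ zeros and $s$
markings contributes
\[
q^{m-1}\ \text{ if }s=0,\qquad q^m\ \text{ if }s=1,\qquad
q^{m+1}P(\oCM_{0,s+1})\ \text{ if }s\geq2 .
\]
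The blocks without markings give the infinite product in
Theorem~\ref{thm:ring}, and the other blocks give the exponential. \qed

\subsection{The point class}
By \eqref{eq:basis}, the top cohomology group of $\CQ$ has dimension one. By
\eqref{R1}, the class
\[
\pt=\prod_{j\in V\setminus\{b\}}\Delta_{bj}
\]
does not depend on $b\in V$. So it is invariant under $S_N$.

\begin{lm}\label{lm:point}
For $n\geq1$, we have $\displaystyle\int_{\CQ_{k,l}}\pt=\frac1{n!\,k}$.
\end{lm}

\begin{proof}
Here we take $b\in N$. The integral over $\CQ$ is the orbifold integral over its
open stratum. The orbifold $Y_V^0/\boldsymbol\mu_k$ is a branched cover of this
stratum of degree $n!$. On $Y_V^0$, the class $\pt$ is the pullback of the class
of the origin under the proper modification $Y_V^0\to\D^{V\setminus\{b\}}$.
Hence
\[
\int_\CQ\pt=\frac{\epsilon}{n!\,k},
\]
where $\epsilon=\pm1$ compares the orientation of \cite{PST} with the complex
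orientation on the connected set of configurations of distinct points in
$Y_V^0$. Both orientations are compatible with adding an interior point. So
$\epsilon$ does not depend on $l$, and we may take $l=1$.

Then $\psi_1=K_1$. Let $e_s$ be the elementary symmetric polynomials in the
classes $\Delta_{1j}$, $j\in N$. By \eqref{R5} and \eqref{R1},
\[
\tfrac12\psi_1e_s=e_1e_s=(s+1)e_{s+1}-s\psi_1e_s .
\]
Since $e_n=\pt$, we obtain $n!\,\pt=2^{-n}(2n-1)!!\,\psi_1^n$.
Theorem~\ref{thm:int} now gives
\[
\blangle\tau_n\sigma^{2n+1}\brangle_0^o=\epsilon\,2^nn! .
\]
This integral is positive by \cite[Theorem 1.4]{PST}, so $\epsilon=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:closed}

\subsection{Even and odd theta characteristics}
Let $g=n+1\geq2$, and let $\CC^m$ be the $m$-fold fiber power of the universal
curve over $\CM_g$. On $\CC^m$ we have the cotangent classes $K_i$ and the
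diagonals $\Delta_{ij}$. Put
\[
\mathsf c_m=\prod_{i=1}^m\Big(\frac12K_i-\sum_{j<i}\Delta_{ij}\Big)\in A^m(\CC^m).
\]

We use the following theorem of Edidin and Graham \cite[Theorem 1(c)]{EG}. Let
$W$ be a vector bundle of rank $2m$ with a nondegenerate quadratic form over a
connected scheme, and let $W_1,W_2$ be isotropic subbundles of rank $m$. Then
\begin{equation}\label{eq:EG}
c_m(W_2)=(-1)^{m-\dim (W_1\cap W_2)}\,c_m(W_1),
\end{equation}
where the dimension is taken in any fiber. With rational coefficients, the same
holds on a smooth connected Deligne--Mumford stack, by passing to a finite cover
by a scheme.

\begin{prop}\label{prop:parity}
The class $\mathsf c_g$ vanishes in $A^g(\CC^g)$.
\end{prop}

\begin{proof}
Pull back $\CC^g$ to the moduli stack of smooth curves with a theta
characteristic of fixed parity. Let $\varpi$ be the universal curve over this
base, $S$ the theta characteristic, and $Z=z_1+\cdots+z_g$ the universal
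divisor. Following \cite{Mum}, consider the bundle
\[
W=\varpi_*\big(S(Z)/S(-Z)\big)
\]
of rank $2g$. The sum of the residues of $\varphi^2$ along $Z$ defines a
quadratic form on $W$. It is nondegenerate: at a point of multiplicity $s$, it
pairs $z^a\sqrt{dz}$ with $z^{-1-a}\sqrt{dz}$ for $-s\leq a<s$.

The subbundle $W_1=\varpi_*(S/S(-Z))$ is isotropic of rank $g$. Since $S(-Z)$
has degree $-1$, the groups $H^0(S(-Z))$ and $H^1(S(Z))$ vanish on every fiber.
So $W_2=\varpi_*S(Z)$ is also a subbundle of $W$ of rank $g$. It is isotropic by
the residue theorem. On each fiber,
\[
W_1\cap W_2=H^0(S).
\]

The class $c_1(S)$ is half the relative canonical class. Filtering $W_1$ by
adding the points one at a time shows that $c_g(W_1)$ is the pullback of
$\mathsf c_g$. By the Grothendieck--Riemann--Roch theorem, $c_g(W_2)$ is the
pullback of a class $\mathsf c'\in A^g(\CC^g)$ which is the same for both
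parities.

Both parities occur on every curve, and pullback to a finite cover is injective.
So \eqref{eq:EG} gives $\mathsf c'=(-1)^g\mathsf c_g$ from the even case, and
$\mathsf c'=(-1)^{g-1}\mathsf c_g$ from the odd case. Hence $\mathsf c_g=0$.
\end{proof}

\subsection{The homomorphism}
Index the factors of $\CC^n$ by $N$, and consider the projection
\[
\pi:\CY=\CC^n\times_{\CM_g}\CM^{rt}_{g,l}\longrightarrow\CM^{rt}_{g,l}.
\]
Contracting the rational tails gives a proper birational map from $\CY$ to the
fiber power $\CC^V$. We pull back the classes $K_i$ and $\Delta_{ij}$ by this
map. Together with the divisors $D_I$, they satisfy \eqref{R1}--\eqref{R4} in
$A^*(\CY)$, for the same reasons as in Lemma~\ref{lm:rel}. The formula for
$\psi_i$ in \eqref{eq:psikappa} holds as well.

Let $\mathsf c\in A^n(\CY)$ be the pullback of $\mathsf c_n$. Integrating over
the $n$ factors, starting with the last, gives the degrees $1,2,\ldots,n$. So
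\begin{equation}\label{eq:deg}
\pi_*\mathsf c=n! .
\end{equation}

For $i\in V$, pull back Proposition~\ref{prop:parity} by the map $\CY\to\CC^g$
whose first $n$ coordinates are those of $\CC^n$ and whose last coordinate is
$z_i$. We obtain
\begin{equation}\label{eq:virt}
\mathsf c\cdot\Big(K_i-2\sum_{j\in N}\Delta_{ij}\Big)=0 .
\end{equation}
For $i\in N$, one of the diagonals pulls back to $-K_i$, in agreement with our
convention for $\Delta_{ii}$. Thus $\mathsf c$ annihilates \eqref{R5}, and the
product $\mathsf c\cdot\alpha\in A^*(\CY)$ is well defined for
$\alpha\in\sA_{n,l}$. Using Theorem~\ref{thm:ring}, we define
\[
\rho(\alpha)=\frac1{n!}\pi_*(\mathsf c\cdot\alpha),\qquad
\alpha\in H^*(\CQ_{2g-1,l}) .
\]

Next, multiply the relation $\mathsf c_g=0$ by $K_g^a$ and push forward along
the last factor of $\CC^g$. After pulling back to $\CY$, the result is
\begin{equation}\label{eq:kappa}
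\mathsf c\cdot2\sum_{j\in N}K_j^a=\mathsf c\cdot\pi^*\kappa_a .
\end{equation}
By Theorem~\ref{thm:ring}, every $\alpha$ is a polynomial in $\kappa_a$,
$\psi_i$ and $D_I$. Let $\alpha'$ be the same polynomial evaluated on
$\CM^{rt}_{g,l}$. By \eqref{eq:kappa}, we have
$\mathsf c\cdot\alpha=\mathsf c\cdot\pi^*\alpha'$. Then \eqref{eq:deg} gives
$\rho(\alpha)=\alpha'$. It follows that $\rho$ is a ring homomorphism onto
$R^*(\CM^{rt}_{g,l})$ with the required values on the generators.

\subsection{The top degree}
It suffices to verify \eqref{eq:main} for $\alpha=\pt$. On $\CC^V$, the product
defining $\pt$ is the class of the small diagonal. There $\mathsf c_n$ restricts
to
\[
\prod_{i=1}^n\Big(i-\frac12\Big)\cdot K^n=\frac{(2n-1)!!}{2^n}K^n .
\]
So $\rho(\pt)$ pushes forward to $\frac{(2n-1)!!}{2^nn!}\kappa_{g-2}$ on
$\CM_g$. Faber's evaluation \cite{Fab} is
\[
\int_{\oCM_g}\kappa_{g-2}\,\lambda_g\lambda_{g-1}
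=\frac{|B_{2g}|}{2^{2g-1}(2g-1)!!\cdot2g}.
\]
Since $n=g-1$ and $k=2g-1$, we find
\[
\int_{\oCM_{g,l}}\rho(\pt)\,\lambda_g\lambda_{g-1}
=\frac{|B_{2g}|}{2^{3g-1}g}\cdot\frac1{n!\,k}.
\]
Lemma~\ref{lm:point} completes the proof of Theorem~\ref{thm:main}. \qed

\begin{ex}
Take seven boundary points and no interior markings, and label the zeros by
$1,2,3$. Multiplying $3K_1=2\Delta_{12}+2\Delta_{13}$ by $\Delta_{12}$ gives
$\Delta_{12}^2=-\frac25\pt$. Hence
\[
\kappa_1=\frac83(\Delta_{12}+\Delta_{13}+\Delta_{23}),\qquad
\kappa_1^2=\frac{512}{15}\pt,\qquad\kappa_2=\frac{16}5\pt .
\]
Applying $\rho$, we recover Faber's relation $\kappa_1^2=\frac{32}3\kappa_2$ on
$\CM_4$.
\end{ex}

\subsection{The stable range}

\begin{proof}[Proof of Corollary \ref{cor:mumford}]
Let $\mathsf U_l$ be the algebra over $\Q[\kappa_1,\kappa_2,\ldots]$ generated
by $\Delta_{ij}$ for $i,j\in L$ and by the $D_I$, subject to
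\eqref{R1}--\eqref{R4} with all indices in $L$.

By Harer stability \cite{Har} and the theorems of Madsen--Weiss \cite{MW} and
Looijenga \cite{Lo2}, in any fixed degree and for large $g$, the ring
$H^*(\CC^l)$ is generated over $\Q[\kappa_1,\kappa_2,\ldots]$ by the
$\Delta_{ij}$, subject only to \eqref{R1}. In that range, the kernel of the
restriction to the diagonal indexed by $I$ is generated by the classes
$\Delta_{ih}-\Delta_{jh}$ with $i,j\in I$.

The space $\CM^{rt}_{g,l}$ is the fiberwise Fulton--MacPherson space of the
universal curve. The presentation of \cite{FM} therefore shows that the
composition
\[
\mathsf U_l\longrightarrow H^*(\CQ_{2g-1,l})\longrightarrow H^*(\CM^{rt}_{g,l})
\]
is an isomorphism in any fixed degree for large $g$. The first map is surjective
by Theorem~\ref{thm:ring}. So both maps are isomorphisms in that degree.

For $l=0$, the $\kappa$ monomials of degree $d$ span $H^{2d}(\CQ_{2n+1,0})$. The
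dimension of this group is the number of partitions of $d$ with at most $n-d$
parts. It equals the number of all partitions of $d$ exactly when $d\leq n-d$.
\end{proof}

\end{document}
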